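\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Fourier's law in arbitrary media]{Fourier's law, local equilibrium and large deviations in arbitrary inhomogeneous media}
\author{Claude}
\date{Autonomous unpublished manuscript}

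\begin{abstract}
We study stochastic models of heat transport on $\Z^d$ whose components consist of two-level degrees of freedom. The number of degrees of freedom and the rate of interaction vary arbitrarily in space, within fixed bounds, and the rate also depends on the nearby energies. There is no duality, no gradient condition and no translation invariance. We prove that every sequence of such media has a subsequence along which the system obeys a nonlinear heat equation, with coefficients determined by the medium alone. Along the same subsequence we prove the large deviation principle of macroscopic fluctuation theory, as well as Fourier's law and local equilibrium in the nonequilibrium steady state. For stationary ergodic media no subsequence is needed.
\end{abstract}
\maketitle

\section{Introduction}

A system driven by heat baths is expected to be close to equilibrium near each macroscopic point, and to carry a current proportional to the temperature gradient. Neither expectation involves any symmetry of the material. The known proofs, however, rely on an exact structure such as duality, or on translation invariance of the medium, at least in law.

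N\'andori \cite{N16} extended the duality of Kipnis, Marchioro and Presutti \cite{KMP82} to systems in which (A) the number of degrees of freedom and (B) the rate of interaction depend on the location. He obtained local equilibrium for smooth or piecewise constant coefficients when $d\ge2$, and for the steady state of an arbitrary chain when $d=1$. He left open general inhomogeneity in higher dimensions and in the hydrodynamic limit. Models of mechanical origin \cite{GG08} have a third feature: (C) the rate depends on the energies, which destroys duality.

Here we treat (A), (B) and (C) together, in every dimension, for degrees of freedom with two energy levels. We assume nothing about the medium beyond uniform bounds and finite range. The result is an analogue for interacting particle systems of the compactness theorem of Spagnolo and Murat--Tartar for elliptic operators \cite{MT97}.

\subsection{Informal description}

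Each site carries some degrees of freedom, each of energy $0$ or $1$. Neighboring degrees of freedom exchange their energies, and those at the boundary are refreshed by heat baths. We show that a sequence of media determines, along a subsequence, a heat capacity $c(x)$ and a matrix $D(x,\rho)$. The mean energy $u$ per degree of freedom and the heat current $J$ then satisfy
\[
c\,\partial_tu+\dv J=0,\qquad J=-D(x,u)\nabla u
\]
for every domain and all initial and boundary data. In a system of linear size $L$, any other history $(u,J)$ has probability about $\exp(-L^dI(u,J))$, where $I$ is the quadratic action predicted in \cite{BDGJL15}.

The usual non-gradient method identifies $D$ through a classification of translation invariant closed forms. In an arbitrary medium there is no separation of scales and no such classification. Instead, we expand the deviation from local equilibrium in correlation functions of order $n=1,2,\dots$. We show that the part of order $n\geq2$ is a limit of gradients of \emph{local} functions, whatever the medium. Only the part of order one oscillates on all scales, and it can be treated like the solution of an elliptic equation.

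\subsection{Earlier work}

The non-gradient method is due to Varadhan \cite{V93} and Quastel \cite{Q92}. For translation invariant rates and one degree of freedom per site, the hydrodynamic limit of our model on the torus is the theorem of Funaki, Uchiyama and Yau \cite{FUY96}. Funaki, Gu and Wang \cite{FGW24} made it quantitative and extended their homogenization estimate to random bond disorder. Lattice gases with independent site disorder, which we do not cover, are treated in \cite{FM03,Q06}. Steady states were studied in \cite{ELS90,FLM11} for gradient systems and in \cite{KLO95} for a non-gradient chain. Large deviations for translation invariant non-gradient systems appear in \cite{Q95,BFG13}. General deterministic or ergodic media have been treated when the rates do not depend on the configuration \cite{J11,FRS21,F22}, or when a gradient structure reduces the problem to a linear one \cite{GJ08}. We know of no earlier result for rates with arbitrary local dependence on both position and configuration.

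Several tools are borrowed. The expansion in a basis in which exchanges do not depend on the density comes from \cite{LOV01,B02}. Cutting off a closed form on a box goes back to \cite{V93}. Correctors that work at all densities appear in \cite{FUY96,FGW24}. We also use Lipschitz truncation \cite{AF84}, the entropy formulation of large deviations \cite{M18}, and the uniqueness arguments of \cite{CM89}. The use of uniqueness for all square integrable controls in the lower bound follows \cite{FG23}.

\subsection{Organization}

Section \ref{sec:model} defines the model and Section \ref{sec:eff} constructs $c$ and $D$. The theorems are stated in Section \ref{sec:res}. Section \ref{sec:5} proves the hydrodynamic limit and the large deviation upper bound, assuming Proposition \ref{prop:key}, which is proved in Section \ref{sec:6}. Section \ref{sec:7} treats the lower bound and the steady state. The Appendix contains the facts we need about the limiting equation.

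\section{The model}\label{sec:model}

Fix integers $d,K\ge1$. A \emph{medium} consists of the following data.

First, integers $1\le\omega_v\le K$ for $v\in\Z^d$. The set of degrees of freedom is $X=\{(v,l):1\le l\le\omega_v\}$, and $x(i)\in\Z^d$ is the location of $i\in X$. A \emph{bond} is a pair of distinct degrees of freedom at equal or neighboring sites. We give each bond an orientation $b=(i,j)$ and write
\[
x(b)=x(i),\qquad z_b=x(j)-x(i),\qquad \eps_b(\eta)=\eta_i-\eta_j
\]
for $\eta\in\{0,1\}^X$. Let $\eta^b$ be $\eta$ with $\eta_i$ and $\eta_j$ exchanged.

Second, for each bond a rate $r_b:\{0,1\}^X\to[1/K,K]$. It depends only on the variables $\eta_k$ with $k\notin b$ and $|x(k)-x(b)|\le K$.

Let $\nu_\rho$ be the product Bernoulli measure of mean $\rho$, and let $\chi(\rho)=\rho(1-\rho)$. The measure $\nu_\rho$ is thermal equilibrium at inverse temperature $\log((1-\rho)/\rho)$. The condition that $r_b$ does not depend on $\eta_i,\eta_j$ is detailed balance.

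For each $L$ we are given a medium, which may depend on $L$. Let $\cD\subset\R^d$ be a bounded Lipschitz domain and $\cD_L=L\cD\cap\Z^d$. The baths are described by a Lipschitz function $g$ on $\R^d$ with values in a compact subset of $(0,1)$. We write $g_i=g(x(i)/L)$. The process $\eta(t)$ lives on the degrees of freedom in $\cD_L$, and we set $\eta=0$ elsewhere. Its generator is $L^2(\mathcal G_1+\mathcal G_2)$, where
\[
(\mathcal G_1f)(\eta)=\sum_{b\subset\cD_L}r_b(\eta)[f(\eta^b)-f(\eta)].
\]
Under $\mathcal G_2$, each $\eta_i$ at a site of $\cD_L$ with a neighbor outside $\cD_L$ is resampled at rate one from the Bernoulli law of mean $g_i$. We denote the set of these $i$ by $\partial_L$.

Fix $T>0$. Let $N_b(t)$ be the net energy transferred from $i$ to $j$ along $b=(i,j)$ up to time $t$. For $\psi\in C_c^\infty(\cD)$ and $p\in C_c^\infty((0,T)\times\cD;\R^d)$, define
\[
\pi_t(\psi)=L^{-d}\sum_i\psi\Big(\frac{x(i)}L\Big)\eta_i(t),\qquad
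\cJ(p)=L^{-d-1}\sum_b\int_0^Tp\Big(t,\frac{x(b)}L\Big)\cdot z_b\,dN_b(t).
\]

Let $B_k(v)$ be the set of degrees of freedom in $v+[-k,k]^d$. We will use two standard inequalities on a cube $B$ of side $k$. If $\tau_{ij}$ exchanges $\eta_i$ and $\eta_j$, and $\|\cdot\|$ is the $\ell^2$ norm on configurations, then
\begin{equation}\label{eq:path}
\sum_{i,j\in B}\|f\circ\tau_{ij}-f\|^2\le Ck^{d+2}\sum_{b\subset B}\|f\circ\tau_b-f\|^2 .
\end{equation}
To see this, join $i$ to $j$ by a path that changes one coordinate at a time. Write $\tau_{ij}$ as a product of exchanges along the path, and note that each exchange is an isometry. Next, exclusion on the complete graph with $N$ vertices and unit rates has spectral gap $N$ \cite{DS87}. With \eqref{eq:path}, this gives for any function $f$ on the $n$-element subsets of $B$, with mean $\bar f$,
\begin{equation}\label{eq:poinc}
\sum_A(f(A)-\bar f)^2\le Ck^2\sum_{(i,j)\subset B}\ \sum_{A\not\ni i,j}\big(f(A\cup\{j\})-f(A\cup\{i\})\big)^2 .
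\end{equation}

\section{The effective medium}\label{sec:eff}

An \emph{array} is a function $Y(b,A)$ of a bond $b$ and a finite set $A\subset X\setminus b$. The \emph{order} of this entry is $|A|+1$. A \emph{potential} is a function $F$ on nonempty finite subsets of $X$. Its gradient is the array
\[
\nabla F(b,A)=F(A\cup\{j\})-F(A\cup\{i\}),\qquad b=(i,j).
\]
For $0<\rho<1$, the functions $e_A^\rho=\prod_{k\in A}(\eta_k-\rho)/\sqrt{\chi(\rho)}$ form an orthonormal basis of $L^2(\nu_\rho)$. We write $Y_b^\rho=\sum_AY(b,A)e_A^\rho$. A direct computation gives
\begin{equation}\label{eq:swap}
G=\sqrt{\chi(\rho)}\sum_AF(A)e_A^\rho\quad\Longrightarrow\quad G(\eta^b)-G(\eta)=\eps_b\,(\nabla F)_b^\rho .
\end{equation}

Define the operator $R(\rho)$ on arrays by $(R(\rho)Y)^\rho_b=r_bY_b^\rho$. It is symmetric in $\ell^2$, with spectrum in $[1/K,K]$. In the basis $1,e^\rho_{\{k\}}$, multiplication by $\eta_k$ has diagonal entries $\rho$, $1-\rho$ and off-diagonal entries $\sqrt{\chi(\rho)}$. Hence
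\begin{equation}\label{eq:R}
R(\rho)=\sum_l\alpha_l(\rho)R_l .
\end{equation}
Here the $\alpha_l$ are finitely many monomials in $\rho$ and $\sqrt{\chi(\rho)}$. The operators $R_l$ are uniformly bounded, act on each $Y(b,\cdot)$ separately, and change $A$ only within distance $K$ of $b$. This formula defines $R(\rho)$ for all $\rho\in[0,1]$. It also shows that $R$ is Lipschitz in the variable $\vartheta(\rho)=\arcsin\sqrt\rho$.

For a lattice box $\Lambda$, $m\in\mathbb N$ and $p\in\R^d$, set
\[
\cA(\Lambda,m,\rho,p)=\min_F\sum_{b:\,x(b)\in\Lambda}\nu_\rho\Big[r_b\big(p\cdot z_b+(\nabla F)^\rho_b\big)^2\Big].
\]
The minimum is over potentials with the following properties:
\begin{itemize}
\item $F(A)=0$ unless $\diam A\le m$ and $A$ is at distance at least $2$ from the complement of $\Lambda$;
\item $|\nabla F|\le m$, and $|F(A)|\le m$ when $|A|\ge2$.
\end{itemize}
Minimizers can be glued, so $\cA$ is subadditive in $\Lambda$. Also $0\le\cA\le C|p|^2|\Lambda|$.

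\begin{definition}
A sequence of media is \emph{convergent} if $\omega_{\lfloor Lx\rfloor}$ converges weak-$*$ to a function $c(x)$, and the limits
\[
\cA_\infty(\Lambda,m,\rho,p)=\lim_LL^{-d}\cA(L\Lambda\cap\Z^d,m,\rho,p)
\]
exist for all half-open dyadic cubes $\Lambda$, all $m$, and all rational $\rho\in(0,1)$ and $p$.
\end{definition}

By the diagonal argument, \emph{every sequence of media has a convergent subsequence}.

\begin{proposition}\label{prop:D}
For a convergent sequence there is a measurable symmetric matrix $D(x,\rho)$, defined for $x\in\R^d$ and $\rho\in[0,1]$, such that
\begin{equation}\label{eq:Dreg}
K^{-1}\le D\le K^3,\qquad |D(x,\rho)-D(x,\rho')|\le C|\vartheta(\rho)-\vartheta(\rho')| .
\end{equation}
For $\Lambda,\rho,p$ as above it satisfies
\begin{equation}\label{eq:cell}
\int_\Lambda p\cdot D(x,\rho)p\,dx=\inf_m\lim_{k\to\infty}\sum_{\Lambda'}\cA_\infty(\Lambda',m,\rho,p),
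\end{equation}
where $\Lambda'$ runs over the dyadic subcubes of $\Lambda$ of side $2^{-k}$.
\end{proposition}

In particular $D$ is H\"older continuous in $\rho$ with exponent $1/2$, and Lipschitz on compact subsets of $(0,1)$.

In all proofs we fix a free ultrafilter on the indices $L$ of the convergent sequence. \emph{Limits and $o(\cdot)$ terms as $L\to\infty$ are taken along it.} Formula \eqref{eq:cell} shows that $D$ does not depend on this choice. A limit statement that holds along every ultrafilter holds along the sequence.

\begin{proof}
{\bf Step 1.} A \emph{test array} is a sequence $Y=(Y^L)$ of arrays such that, for some $m$, we have $|Y^L|\le m$, and $Y^L(b,A)=0$ unless $\diam(b\cup A)\le m$ and $|x(b)|\le mL$. Let $\cH$ be the Hilbert space obtained from test arrays with the inner product
\[
\langle Y,Y'\rangle=\lim L^{-d}\sum_{b,A}Y^L(b,A)Y'^L(b,A).
\]
It is the orthogonal sum of its parts of order $1,2,\dots$.

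A bounded continuous function $\psi$ acts on $\cH$ through multiplication by $\psi(x(b)/L)$. For a test array, $\|\psi Y\|\le C_Y\|\psi\|_{L^2}$. The action therefore extends to $L^\infty(\R^d)$, and bounded almost everywhere convergence of multipliers implies strong convergence. Multipliers commute with the $R_l$.

A \emph{test potential} is a sequence $F=(F^L)$ such that $\nabla F$ is a test array, $\max_i|F^L(\{i\})|=o(L)$, and the values on sets with $|A|\ge2$ are bounded and vanish when $\diam A$ exceeds some fixed number. Let $\cP\subset\cH$ be the closure of the gradients of test potentials. It is the sum of its parts of each order.

For smooth $\psi$, multiply $F(A)$ by the value of $\psi(\cdot/L)$ at a chosen point of $A$. The result is a test potential with gradient $\psi\nabla F+o(1)$. Hence $\cP$ is invariant under all multipliers.

{\bf Step 2.} For $p\in C_c(\R^d;\R^d)$, let $\iota p$ be the array of order one with $\iota p(b,\emptyset)=p(x(b)/L)\cdot z_b$. Then $\|\iota p\|\le K\|p\|_{L^2}$, so $\iota$ extends to $L^2$. By orthogonal projection there is a unique $S_\rho p$ with
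\[
S_\rho p\in\iota p+\cP,\qquad R(\rho)S_\rho p\perp\cP .
\]
The operator $S_\rho$ is bounded, commutes with multipliers, and is Lipschitz in $\vartheta(\rho)$. Thus $S_\rho^*R(\rho)S_\rho$ is a symmetric operator on $L^2(\R^d;\R^d)$ that commutes with multipliers. It is therefore multiplication by a matrix field $D(x,\rho)$. Defining this field first for rational $\rho$, we obtain a version with the continuity in \eqref{eq:Dreg}.

The upper bound on $D$ follows by comparing $S_\rho p$ with $\iota p$. For the lower bound, let $\iota_1p$ be the restriction of $\iota p$ to bonds between degrees of freedom of the form $(v,1)$. Summation by parts gives $\iota_1p\perp\cP$. Hence $\langle S_\rho p,\iota_1p\rangle=\|p\|^2_{L^2}=\|\iota_1p\|^2$, and so $\|S_\rho p\|\ge\|p\|_{L^2}$.

{\bf Step 3.} The left side of \eqref{eq:cell} is the infimum of $\langle Y,R(\rho)Y\rangle$ over $Y=1_\Lambda(\iota p+\nabla F)$, with $F$ a test potential. The limit in $k$ on the right exists by subadditivity.

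Fix $m$ and glue the minimizers on the boxes $L\Lambda'$. The resulting potential satisfies $|F(\{i\})|\le Cm2^{-k}L$. Letting $k\to\infty$ slowly with $L$ gives a test potential, and proves ``$\le$''.

Conversely, fix a test potential $F$, an integer $k$ and $\delta>0$. Multiply $F$ by a smooth cutoff that vanishes near the faces of the cubes $\Lambda'$ and equals one on $\Lambda$ outside a set of measure $\delta$. The product is admissible on each $L\Lambda'$, with an $m$ depending only on $F$. Its energy exceeds $\langle Y,R(\rho)Y\rangle$ by at most $C_F\delta$. This proves ``$\ge$''.
\end{proof}

We also need time dependent versions. Let $\cH_T=L^2(0,T;\cH)$ and $\cP_T=L^2(0,T;\cP)$. Bounded functions of $(t,x)$ act on both. For a measurable $u(t,x)$ with values in $[0,1]$, put $R[u]=\sum_l\alpha_l(u)R_l$. If $u$ takes finitely many values, put $S_u=\sum_\rho1_{\{u=\rho\}}S_\rho$. Define $S_u$ in general by uniform approximation. Then, for $p,p'\in L^2(dt\,dx)$,
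\begin{equation}\label{eq:S}
S_up\in\iota p+\cP_T,\qquad R[u]S_up\perp\cP_T,\qquad
\langle\iota p',R[u]S_up\rangle=\iint p'\cdot D(x,u)p .
\end{equation}

\section{Local equilibrium and Fourier's law}\label{sec:res}

Unless stated otherwise, the sequence of media is convergent, with coefficients $c$ and $D$. These do not depend on $\cD$, $g$ or the initial data.

Let $\cK$ be the set of pairs $(u,J)$ on $(0,T)\times\cD$ with
\[
0\le u\le1,\qquad u-g\in L^2(0,T;H^1_0(\cD)),\qquad J\in L^2,\qquad c\,\partial_tu+\dv J=0 .
\]
Such a $u$ belongs to $C([0,T];L^2)$. On $\cK$ define
\[
I(u,J)=\frac14\iint\frac{(J+D\nabla u)\cdot D^{-1}(J+D\nabla u)}{\chi(u)}\,dx\,dt,\qquad D=D(x,u),
\]
with $0/0=0$. The action is finite exactly when
\begin{equation}\label{eq:control}
J=-D(x,u)\nabla u+2\sqrt{\chi(u)}\,D(x,u)\,a
\end{equation}
for some $a\in L^2$. If $a$ is chosen to vanish where $\chi(u)=0$, then $I=\iint a\cdot D(x,u)a$. The following lemma is proved in the Appendix.

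\begin{lemma}\label{lem:pde}
Fix $a\in L^2$.
\begin{enumerate}
\item[(a)] Two solutions of \eqref{eq:control} in $\cK$ with ordered initial values remain ordered. In particular, the initial value determines the solution.
\item[(b)] Let $(u,J)\in\cK$ solve \eqref{eq:control}. Let $(u_n,J_n)\in\cK$ have the same initial value and solve \eqref{eq:control} up to an error tending to zero in $L^2$. Then $u_n\to u$ in $L^2$, $J_n\to J$ weakly, and $u_n(t)\to u(t)$ weakly for each $t$.
\item[(c)] The equation $\dv(D(x,\bar u)\nabla\bar u)=0$ has a unique solution $\bar u\in g+H^1_0(\cD)$ with $0\le \bar u\le1$. The solutions of \eqref{eq:control} with $a=0$ converge to $\bar u$ in $L^1(\cD)$ as $t\to\infty$, uniformly in the initial value.
\end{enumerate}
\end{lemma}

\subsection{Hydrodynamic limit}

We say that the initial distributions are \emph{associated with} a measurable $u_0:\cD\to[0,1]$ if $\pi_0(\psi)\to\int cu_0\psi$ in probability for every $\psi$. Let $\mu_t$ be the law of $\eta(t)$. For a measure $\mu$, let $\Delta_k(\mu,x,\rho)$ be the total variation distance between the restrictions of $\mu$ and $\nu_\rho$ to $B_k(\lfloor Lx\rfloor)$.

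\begin{theorem}\label{thm1}
Let the initial distributions be associated with $u_0$. The problem
\[
c(x)\,\partial_tu=\dv\big(D(x,u)\nabla u\big),\qquad u(0)=u_0,\qquad u|_{\partial\cD}=g
\]
has a unique weak solution with $(u,-D\nabla u)\in\cK$. For all $t,\psi,p$,
\[
\pi_t(\psi)\to\int cu(t)\psi,\qquad \cJ(p)\to-\iint p\cdot D(x,u)\nabla u
\]
in probability. Moreover local equilibrium holds: for every $k$,
\begin{equation}\label{eq:LE}
\int_0^T\!\!\int_\cD\Delta_k\big(\mu_t,x,u(t,x)\big)\,dx\,dt\to0 .
\end{equation}
\end{theorem}

Let $\Phi_L$ be any finite vector of observables of the form $\pi_t(\psi)$ or $\cJ(p)$. Let $\Phi(u,J)$ be the corresponding vector of integrals $\int cu(t)\psi$ and $\iint J\cdot p$.

\begin{theorem}\label{thm2}
Let the initial configurations be deterministic and associated with $u_0$. Then $\Phi_L$ satisfies the large deviation principle with speed $L^d$ and good rate function
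\[
y\mapsto\inf\{I(u,J):(u,J)\in\cK,\ u(0)=u_0,\ \Phi(u,J)=y\}.
\]
\end{theorem}

\subsection{Nonequilibrium steady state}

The process is a finite irreducible Markov chain. Let $\mu^{(L)}$ be its invariant measure.

\begin{theorem}\label{thm3}
Let $\bar u$ be as in Lemma \ref{lem:pde}(c).
\begin{enumerate}
\item[(a)] For every $\psi$ and $\delta>0$ there is $\gamma>0$ such that, for large $L$,
\[
\mu^{(L)}\Big(\Big|\pi(\psi)-\int c\bar u\psi\Big|>\delta\Big)\le e^{-\gamma L^d}.
\]
\item[(b)] Fourier's law holds: for $p\in C_c^\infty(\cD;\R^d)$,
\[
L^{1-d}\sum_bp\Big(\frac{x(b)}L\Big)\cdot z_b\ \mu^{(L)}(r_b\eps_b)\to-\int p\cdot D(x,\bar u)\nabla\bar u .
\]
\item[(c)] For every $k$, $\int_\cD\Delta_k(\mu^{(L)},x,\bar u(x))\,dx\to0$.
\end{enumerate}
For an arbitrary sequence of media, convergent or not, (c) holds with $\bar u(x)$ replaced by the mean energy $\mu^{(L)}(\eta_{(\lfloor Lx\rfloor,1)})$.
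\end{theorem}

\begin{corollary}
Let the medium be random, independent of $L$, and stationary and ergodic under translations. Then almost surely the full sequence is convergent, $c=\E\,\omega_0$, and $D(x,\rho)=D(\rho)$ is deterministic. Thus Theorems \ref{thm1}--\ref{thm3} hold for almost every realization.
\end{corollary}

\begin{proof}
The process $\Lambda\mapsto\cA(\Lambda,m,\rho,p)$ is stationary, subadditive and bounded by a multiple of the volume. The subadditive ergodic theorem \cite{AK81,DM86} says that such a process, divided by the volume, converges almost surely along the dilates of any fixed cube. By ergodicity the limit is a constant independent of the cube. Now use \eqref{eq:cell}, and the ergodic theorem for $\omega$.
\end{proof}

Formula \eqref{eq:cell} is local. It therefore also covers, for instance, different ergodic media joined along an interface. The transmission condition is then part of the weak formulation.

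\subsection{Possible extensions}

Our results have two limitations. First, the energy of a degree of freedom is bounded, so the Gamma distributed models of \cite{KMP82,N16,GG08} are not included. For those, the current carried by rare large energies would have to be controlled. Second, local equilibrium is proved at all but a vanishing fraction of points, whereas \cite{N16} obtains it at each fixed point.

\section{Proof of Theorem \ref{thm1} and of the upper bound}\label{sec:5}

We condition the process on an event of interest and on its macroscopic profile. We then show that the entropy of this conditioning is at least the action of the profile.

\subsection{Entropy}

Let $P_\mu$ be the law of the process on $[0,T]$ started from $\mu$. Below, $Q$ is always the law of a Markov chain with bounded rates, conditioned on an event of positive probability. We write $\E$ for its expectation and $\mu_t$ for its marginals, which are Lipschitz in $t$. We set $q_i(t)=\E\,\eta_i(t)$.

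The \emph{cost} of $Q$ is the relative entropy $H(Q)=H(Q|P_{\mu_0})$. It is convex in $Q$, and $H(P_\mu(\cdot|\Omega))\le-\log P_\mu(\Omega)$. Let $\lambda(\eta,\eta')$ denote the jump rates of the process. The exponential martingale and the entropy inequality give, for bounded $f(t,\eta,\eta')$,
\begin{equation}\label{eq:mart}
\E\sum_{\rm jumps}f\le H(Q)+\E\int_0^T\sum_{\eta'}\lambda(\eta(t),\eta')\big(e^{f(t,\eta(t),\eta')}-1\big)\,dt .
\end{equation}

Put $\cE_{ij}(t)=\|\sqrt{\mu_t}\circ\tau_{ij}-\sqrt{\mu_t}\|^2$. If $Z$ does not depend on $\eta_i,\eta_j$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|\E[\eps_bZ]|^2\le\cE_b\ \E[|\eps_b|Z^2].
\end{equation}

\begin{lemma}\label{lem:fisher}
If $H(Q_L)=O(L^d)$, then
\[
L^2\int_0^T\Big(\sum_b\cE_b+\sum_{i\in\partial_L}(q_i-g_i)^2\Big)dt=O(L^d).
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the product measure with means $g_i$. By mixing $Q$ with an arbitrarily small multiple of $P_\nu$, we may assume that $\mu_t$ is bounded below. Apply \eqref{eq:mart} to the increments of $G=\frac12\log(\mu_t/\nu)$. Since $\E\,\partial_tG=0$, the left side is half the change of $H(\mu_t|\nu)$. It is therefore at least $-CL^d$.

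Consider a bond $b$ and a pair of configurations $\eta\ne\eta^b$, with probabilities $m$ and $m'$. Its contribution to the integrand on the right is
\[
L^2r_b\big(2\sqrt{mm'}\cosh s-m-m'\big),\qquad |s|\le C/L .
\]
Summing over pairs gives at most $-L^2\cE_b/(2K)+C$. By Cauchy--Schwarz, the resampling of $\eta_i$ contributes at most
\[
L^2\Big[\big(\sqrt{g_iq_i}+\sqrt{(1-g_i)(1-q_i)}\big)^2-1\Big]\le-L^2(q_i-g_i)^2 .\qedhere
\]
\end{proof}

A \emph{field} is a family of functions $Z_b(t,\eta)$, bounded uniformly in $L,b,t,\eta$, such that $Z_b$ does not depend on the two variables of $b$. For fields we define the $L$-dependent quantities
\begin{gather*}
\bV(Z)=-L^{1-d}\int_0^T\sum_b\E[\eps_bZ_b]\,dt,\qquad
\bW(Z)=L^{-d-1}\,\E\sum_b\int_0^TZ_b\,dN_b,\\
(Z,Z')=L^{-d}\int_0^T\sum_b\E\big[r_b|\eps_b|Z_bZ_b'\big]\,dt .
\end{gather*}

\begin{lemma}\label{lem:fields}
If $h=\lim L^{-d}H(Q_L)<\infty$, then for every field $Z$,
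\begin{gather}
\bW(Z)+\bV(rZ)\le h+\tfrac12(Z,Z)+o(1),\label{eq:WV}\\
|\bV(Z)|+|\bW(Z)|\le C(Z,Z)^{1/2}+o(1),\label{eq:bdd}
\end{gather}
where $C$ does not depend on $Z$.
\end{lemma}

\begin{proof}
For \eqref{eq:WV}, apply \eqref{eq:mart} with $f=\eps_bZ_b/L$ on exchanges and expand the exponential. The bound on $\bV$ follows from \eqref{eq:CS} and Lemma \ref{lem:fisher}. The bound on $\bW$ then follows by applying \eqref{eq:WV} to $sZ$ and optimizing over $s\in\R$.
\end{proof}

\subsection{Deterministic profiles}

Fix a countable family of test functions $\psi$ that is dense in the uniform norm. Call $(Q_L)$ \emph{sharp} if $H(Q_L)=O(L^d)$ and $\pi_t(\psi)$ converges in probability to a constant for all rational $t$ and all $\psi$ in this family.

Any conditioning can be refined to achieve the second property. List these observables as $O_1,O_2,\dots$, preceded by the components of a given vector $\Phi_L$. Put $n=\lfloor L^{1/4}\rfloor$. Partition the conditioning event according to the integer parts of $n\arctan O_l$, $l\le n$, and keep the most likely part. There are $e^{o(L^d)}$ parts, so the probability decreases by a factor $e^{-o(L^d)}$ at worst. On the part we keep, each $O_l$ converges uniformly to a constant in $[-\infty,\infty]$. If the cost is $O(L^d)$, these constants are finite, because $\E\,\cJ(p)$ is bounded by \eqref{eq:bdd}. We call this procedure \emph{refinement}.

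\begin{lemma}\label{lem:sharp}
If $(Q_L)$ is sharp, there is $(u,J)\in\cK$ such that
\begin{itemize}
\item $\pi_t(\psi)\to\int cu(t)\psi$ in probability for all $t$ and $\psi$;
\item $\E\,\cJ(p)\to\iint J\cdot p$ for all $p$;
\item \eqref{eq:LE} holds, and $J=\nabla u=0$ almost everywhere on $\{\chi(u)=0\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s$ be rational and let $y$ be the limit of $\pi_s(\psi)$. The jump of $|\pi_t(\psi)-y|$ at a bond $b$ has the form $L^{-d-1}\eps_bZ_b$ for a field $Z$. Restricting this field to $[s,t]$ and using \eqref{eq:bdd}, we get
\[
\E|\pi_t(\psi)-y|\le C_\psi(t-s)^{1/2}+o(1),
\]
uniformly in $t\ge s$. Thus $\pi_t(\psi)$ converges in probability, uniformly in $t$, to a continuous deterministic function. By density this holds for every $\psi$. The limit measure lies between $0$ and $c\,dx$, so it equals $cu(t)\,dx$ with $0\le u\le1$.

To prove \eqref{eq:LE}, let $x$ range over a compact subset of $\cD$. Let $U=\sum_jw_j\eta_j$ be a smooth average at scale $\delta L$ around $Lx$. Take distinct $i_1,\dots,i_n\in B_k(\lfloor Lx\rfloor)$ and exchange them with $j_1,\dots,j_n$, chosen independently with law $w$. An exchange moves $\mu_t$ by at most $\cE_{ij}^{1/2}$ in total variation. Therefore
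\[
\big|\E[\eta_{i_1}\cdots\eta_{i_n}]-\E[U^n]\big|\le\sum_{l=1}^n\sum_jw_j\cE_{i_lj}^{1/2}+O((\delta L)^{-d}).
\]
By \eqref{eq:path} and Lemma \ref{lem:fisher}, the integral of the right side over $(t,x)$ is at most $C_k\delta+o(1)$. As $L\to\infty$, $U$ converges in probability, uniformly in $(t,x)$, to a weighted average of $u(t,\cdot)$ at scale $\delta$. This average tends to $u(t,x)$ almost everywhere as $\delta\to0$. So all local moments converge to those of $\nu_{u(t,x)}$, which proves \eqref{eq:LE}. In particular, $q\to u$ in $L^2$.

Extend $q$ and $u$ by $g$ outside the domain. By \eqref{eq:CS} and Lemma \ref{lem:fisher}, the discrete gradients $L(q_j-q_i)$ are locally bounded in $L^2(dt\,dx)$, including those across the boundary. Hence $u-g\in L^2(0,T;H_0^1(\cD))$. Its gradient vanishes almost everywhere on level sets of $u$.

Finally, \eqref{eq:bdd} and \eqref{eq:LE} give $|\lim\E\,\cJ(p)|\le C\|\sqrt{\chi(u)}\,p\|_{L^2}$. The limit is thus represented by some $J\in L^2$ that vanishes where $\chi(u)=0$. Conservation of energy gives $c\,\partial_tu+\dv J=0$.
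\end{proof}

\subsection{Identification of the current}\label{sec:ident}

Fix a sharp sequence with limit $(u,J)$. For $\delta>0$ let
\[
\mathcal U=\{(t,x)\in(0,T)\times\cD:\ \delta<u(t,x)<1-\delta,\ \dist(x,\partial\cD)>\delta\}.
\]
Divide space-time into \emph{cells}, which are cubes of side $1/\lceil\log L\rceil$. For a bounded function $\zeta$, let $\zeta^L$ be its average on each cell. Let $\rho_L$ be $u^L$ truncated to $[\delta,1-\delta]$. Then $\rho_L\to u$ in $L^2(\mathcal U)$.

Consider finite sums $Y=\sum_l\zeta_lY_l$, where the $Y_l$ are test arrays and the $\zeta_l$ are bounded functions vanishing outside $\mathcal U$. These sums are dense in $1_{\mathcal U}\cH_T$. To each of them we associate the field
\[
Y^\sharp_b=\sum_l\zeta_l^L\,(Y_l^L)_b^{\rho_L},
\]
with $\zeta_l^L$ and $\rho_L$ evaluated at $(t,x(b)/L)$. This field is bounded and has bounded range. So \eqref{eq:LE} gives
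\begin{equation}\label{eq:iso}
\lim(Y^\sharp,Y'^\sharp)=2\langle\chi(u)Y,R[u]Y'\rangle .
\end{equation}
By \eqref{eq:R}, the difference $rY^\sharp-(R[u]Y)^\sharp$ tends to zero in the norm defined by $(\cdot,\cdot)$.

By \eqref{eq:bdd} and \eqref{eq:iso}, there are $V,W\in1_{\mathcal U}\cH_T$ with
\[
\langle V,Y\rangle=\lim\bV(Y^\sharp),\qquad\langle W,Y\rangle=\lim\bW(Y^\sharp).
\]
The element $V$ records the deviation from local equilibrium at order $1/L$, and $W$ records the microscopic current. The following proposition takes the place of the classification of closed forms.

\begin{proposition}\label{prop:key}
$W\perp\cP_T$ and $V-1_{\mathcal U}\,\iota\nabla u\in\cP_T$.
\end{proposition}

Let $p\in L^2$ vanish outside $\mathcal U$. By the definition of $J$, we have $\langle W,\iota p\rangle=\iint J\cdot p$. So Proposition \ref{prop:key} and \eqref{eq:S} give
\begin{equation}\label{eq:ident}
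\langle W,S_up\rangle+\langle V,R[u]S_up\rangle=\iint\big(J+D(x,u)\nabla u\big)\cdot p .
\end{equation}
In the limit, \eqref{eq:WV} reads
\[
\langle W,Y\rangle+\langle V,R[u]Y\rangle\le h+\langle\chi(u)Y,R[u]Y\rangle ,
\]
and this extends by continuity to all $Y\in1_{\mathcal U}\cH_T$. Taking $Y=S_up$, we find
\[
\iint\Big[(J+D\nabla u)\cdot p-\chi(u)\,p\cdot Dp\Big]\le h .
\]
Now optimize over $p$ and let $\delta\to0$. Since $J=\nabla u=0$ where $\chi(u)=0$, we conclude that \emph{every sharp sequence satisfies}
\begin{equation}\label{eq:main}
I(u,J)\le\lim L^{-d}H(Q_L).
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm2}]
Let $\mathcal F$ be closed, and suppose that $P(\Phi_L\in\mathcal F)=e^{-(h+o(1))L^d}$ with $h<\infty$. Condition on this event and refine. We obtain a sharp sequence of cost at most $(h+o(1))L^d$. Its limit satisfies $u(0)=u_0$ and $\Phi(u,J)\in\mathcal F$. By \eqref{eq:main}, $I(u,J)\le h$.
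\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose events of probability tending to one on which $\pi_0(\psi)\to\int cu_0\psi$ uniformly, for each $\psi$ in the countable family. Intersect them with any events whose probability does not tend to zero. Then condition and refine. The cost is $o(L^d)$, so the limit has $u(0)=u_0$ and $I(u,J)=0$.

This proves existence of a solution, and uniqueness is Lemma \ref{lem:pde}(a). Applying the same argument to $\{|\Phi_L-\Phi(u,J)|\ge\delta\}$ shows that the probability of this event tends to zero. Hence the unconditioned process is itself sharp, and Lemma \ref{lem:sharp} gives \eqref{eq:LE}.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:6}

Since $\cP$ is the sum of its parts of each order, we treat the orders separately.

For arrays of order one, $Y^\sharp$ does not involve $\rho_L$. So in order one, $\bV$ and $\bW$ define elements $\tilde V,\tilde W$ on all of $(0,T)\times\cD$, and the parts of order one of $V,W$ are $1_{\mathcal U}\tilde V$ and $1_{\mathcal U}\tilde W$. As $\cP_T$ is invariant under multipliers, it suffices in order one to work with $\tilde V,\tilde W$ and smooth compactly supported multipliers.

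\subsection{The current is orthogonal to gradients}

Let $F$ be a test potential of order one and let $\zeta$ be smooth and compactly supported. Put $G=\sum_i\zeta(t,x(i)/L)F(\{i\})\eta_i$. Both $G$ and $\partial_tG$ are $o(L^{d+1})$. Hence the sum of the jumps of $G$ along any path is $o(L^{d+1})$. The jump at $b$ is $\eps_b(\zeta\nabla F(b,\emptyset)+o(1))$. By \eqref{eq:bdd}, we get $\langle\tilde W,\zeta\nabla F\rangle=0$.

Now let $F$ have order $n\ge2$, and let $\zeta$ be bounded and vanish outside $\mathcal U$. Put
\[
G=\sum_A\zeta^L\sqrt{\chi(\rho_L)}\,F(A)\,e_A^{\rho_L},
\]
where $\zeta^L$ and $\rho_L$ are evaluated at a chosen point of $A$. This function is $O(L^d)$, and it is constant in time except at $O(\log L)$ instants. So the sum of its jumps at exchanges is again $o(L^{d+1})$.

The jump at $b$ is $\eps_bZ_b$ for a field $Z$. By \eqref{eq:swap}, $Z_b=(\zeta\nabla F)_b^\sharp$ unless $b$ is within bounded distance of the boundary of a cell. Such bonds form a vanishing fraction, so \eqref{eq:bdd} gives $\langle W,\zeta\nabla F\rangle=0$. Thus $W\perp\cP_T$.

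\subsection{Correlations of order one}

Fix smooth compactly supported functions $\zeta(t)$ and $\psi(x)$. Use the superscript $\zeta$ for integration against $\zeta(t)\,dt$. We must show that $\psi(\tilde V^\zeta-\iota\nabla u^\zeta)\in\cP$.

Let $f_L$ be the mollification of $\psi u^\zeta$ at scale $1/\log L$, and put
\[
\varphi_i=L\big(\psi(x(i)/L)\,q_i^\zeta-f_L(x(i)/L)\big).
\]
By Lemma \ref{lem:fisher} and the convergence $q\to u$,
\[
\sum_b|\nabla\varphi(b)|^2=O(L^d),\qquad\sum_i\varphi_i^2=o(L^{d+2}).
\]
Since $-\E\,\eps_b=q_j-q_i$, the pairings of $\nabla\varphi$ with test arrays converge to those of $\psi(\tilde V^\zeta-\iota\nabla u^\zeta)$. However, $\nabla\varphi$ need not be bounded, so we truncate it.

Let $\mathcal M$ be the discrete maximal function of $v\mapsto\sum_{b\text{ at }v}|\nabla\varphi(b)|$. The Poincar\'e inequality on dyadic cubes gives the usual pointwise estimate
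\[
|\varphi_i-\varphi_j|\le C(1+|x(i)-x(j)|)\big(\mathcal M(x(i))+\mathcal M(x(j))\big).
\]
Thus $\varphi$ is $CM$-Lipschitz on the set $\{\mathcal M\le M\}$. By the maximal inequality, the complement of this set has $O(L^d/M^2)$ points. Extend $\varphi$ from this set with the same Lipschitz constant. Then truncate its values at a level $s_L=o(L)$, chosen so that $|\varphi_i|>s_L$ for only $o(L^d)$ indices. Finally multiply by a smooth cutoff equal to one on a neighborhood of $\bar\cD$.

The result $\varphi^M$ is a test potential. It agrees with $\varphi$ outside $CL^d/M^2+o(L^d)$ points, and $|\nabla\varphi^M|\le CM$. Hence $\|\nabla\varphi^M\|\le C$ uniformly in $M$. By Cauchy--Schwarz, the normalized pairing of $\nabla\varphi-\nabla\varphi^M$ with a test array $Y$ is at most $C_Y/M+o(1)$.

So $\psi(\tilde V^\zeta-\iota\nabla u^\zeta)$ is a weak limit of elements of $\cP$, and therefore belongs to $\cP$.

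\subsection{Correlations of order $n\ge2$}

Let $V_n$ be the part of $V$ of order $n$. Let $\zeta(t,x)$ be bounded and vanish outside $\mathcal U$. It suffices to show that $\int\zeta V_n\,dt\in\cP$. Constants below may depend on $n$, $\zeta$ and $\delta$.

We use that a function of $n\ge2$ points, with controlled gradient, cannot concentrate near the diagonal.

\begin{lemma}\label{lem:trace}
Let $f$ be a function with mean zero on the $n$-element subsets of a cube $B$ of side $k$. Put $\Gamma=\sum|\nabla f(b,A)|^2$, the sum being over $b\cup A\subset B$. Then for each $m$ and large $k$,
\[
\sum_{\diam A\le m}f(A)^2\le C_mk^{3/2}\,\Gamma .
\]
\end{lemma}

\begin{proof}
Cover $B$ by subcubes $B'$ of side about $\sqrt k$, with bounded overlap, so that every set of diameter at most $m$ lies in one of them. Let $f_{B'}$ be the mean of $f$ over the $n$-element subsets of $B'$. By \eqref{eq:poinc},
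\[
\sum_{B'}\sum_{A\subset B'}(f(A)-f_{B'})^2\le Ck\Gamma .
\]
Among the $n$-element subsets of $B'$, the fraction with diameter at most $m$ is at most $C_mk^{-d(n-1)/2}\le C_mk^{-1/2}$. Hence
\[
\sum_{B'}\ \sum_{A\subset B',\ \diam A\le m}f_{B'}^2\le C_mk^{-1/2}\sum_{A\subset B}f(A)^2\le C_mk^{3/2}\Gamma,
\]
by \eqref{eq:poinc} again.
\end{proof}

Fix $k$ and $M$. For $z\in\Z^d$, call the pair $(t,z)$ \emph{good} if
\begin{enumerate}
\item[(i)] $B_k(z)$ lies in $\cD_L$ and, after division by $L$, in the spatial part of a single cell;
\item[(ii)] the restriction of $\mu_t$ to $B_k(z)$ is at most $2\nu_\rho$, where $\rho=\rho_L(t,z/L)$;
\item[(iii)] $L^2\sum_{b\subset B_k(z)}\cE_b(t)\le M$.
\end{enumerate}
By \eqref{eq:LE}, Lemma \ref{lem:fisher} and Markov's inequality,
\begin{equation}\label{eq:bad}
L^{-d}\int_0^T\sum_z|\zeta^L(t,z/L)|\,1_{\{(t,z)\text{ not good}\}}\,dt\le C_k/M+o(1).
\end{equation}

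For a good pair and $A\subset B_k(z)$ with $|A|=n$, define the correlation function
\[
f_{t,z}(A)=L\sqrt{\chi(\rho)}\ \E\,e_A^\rho(\eta(t))-\text{const}.
\]
The constant is chosen so that $f_{t,z}$ has mean zero. Its gradient is
\begin{equation}\label{eq:gradf}
\nabla f_{t,z}(b,A)=-L\,\E[\eps_be_A^\rho].
\end{equation}
Apply \eqref{eq:CS} to linear combinations of the $e_A^\rho$. By (ii) and orthonormality,
\begin{equation}\label{eq:bessel}
\sum_A|\nabla f_{t,z}(b,A)|^2\le2L^2\cE_b(t).
\end{equation}
The constant here does not depend on $k$.

Let $\theta$ be a Lipschitz function supported in $[-\frac12,\frac12]^d$, with $\theta\geq0$ and $\int\theta^n=1$. Put $\theta_z(A)=\prod_{i\in A}\theta((x(i)-z)/k)$, and define
\[
F(A)=k^{-d}\sum_z\int_0^T\zeta^L(t,z/L)\,1_{\{(t,z)\text{ good}\}}\,\theta_z(A)f_{t,z}(A)\,dt .
\]
By (iii), \eqref{eq:bessel} and \eqref{eq:poinc}, $F$ is bounded uniformly in $L$. It has bounded range, so it is a test potential.

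We first bound its gradient. For $b=(i,j)$,
\begin{equation}\label{eq:prod}
\nabla(\theta_zf)(b,A)=\theta_z(A\cup\{j\})\nabla f(b,A)+f(A\cup\{i\})\nabla\theta_z(b,A),
\end{equation}
and $|\nabla\theta_z|\le C/k$. So \eqref{eq:poinc} and \eqref{eq:bessel} give
\[
\sum_{b,A}|\nabla(\theta_zf_{t,z})|^2\le CL^2\sum_{b\subset B_k(z)}\cE_b(t).
\]
At most $Ck^d$ values of $z$ contribute to a given $(b,A)$. Cauchy--Schwarz and Lemma \ref{lem:fisher} now give $\|\nabla F\|\le C$, uniformly in $k$ and $M$.

Next we pair $\nabla F$ with a fixed test array $Y$ of order $n$, treating the two terms of \eqref{eq:prod} separately.

In the second term only sets of bounded diameter occur. By Cauchy--Schwarz, Lemma \ref{lem:trace} and Lemma \ref{lem:fisher}, its contribution is at most $C_Yk^{-1}k^{3/4}$.

In the first term, $k^{-d}\sum_z\theta_z(A\cup\{j\})=1+O(1/k)$ on the support of $Y$. By \eqref{eq:gradf}, this term would be $\bV((\zeta Y)^\sharp)+O(1/k)$ if all pairs were good. The omitted terms are controlled by $|L\,\E[\eps_be_A^{\rho_L}]|\le CL\,\cE_b^{1/2}$. By Cauchy--Schwarz and \eqref{eq:bad}, they total at most $C_{Y,k}M^{-1/2}+o(1)$.

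We conclude that
\[
\Big|\langle\nabla F,Y\rangle-\Big\langle\int\zeta V_n\,dt,\,Y\Big\rangle\Big|\le C_Yk^{-1/4}+C_{Y,k}M^{-1/2}.
\]
Let $M\to\infty$ and then $k\to\infty$. Since $\|\nabla F\|$ stays bounded, $\int\zeta V_n\,dt$ lies in the weak closure of $\cP$, which is $\cP$. This completes the proof of Proposition \ref{prop:key}. \qed

\section{Proof of the lower bound and of Theorem \ref{thm3}}\label{sec:7}

\subsection{The lower bound in Theorem \ref{thm2}}

Let $(u,J)\in\cK$ have $u(0)=u_0$ and finite action. Choose $a$ as in \eqref{eq:control}, with $I(u,J)=\iint a\cdot D(x,u)a$. Let $O$ be a neighborhood of $\Phi(u,J)$. We tilt the rates by an approximation of $S_ua/\sqrt{\chi(u)}$, in which the value of $u$ is read from the configuration. Below, $\gamma>0$ is small and $C$ does not depend on $\gamma$.

{\bf Step 1: the tilt.} Choose points $\rho_l$ and a finite continuous partition of unity $(\theta_l)$ on $[0,1]$ such that $\|S_\rho-S_{\rho_l}\|\le\gamma$ on the support of $\theta_l$. Choose $Y_l$ with $\sum_l\|Y_l-S_{\rho_l}a\|\le\gamma$, each $Y_l$ being a finite sum of test arrays multiplied by functions in $C_c^\infty((0,T)\times\cD)$. Put $Y(\rho)=\sum_l\theta_l(\rho)Y_l$. For every measurable $u'$ with values in $[0,1]$,
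\begin{equation}\label{eq:Yu}
\|Y(u')-S_{u'}a\|\le C\gamma .
\end{equation}

Let $0\le\kappa\le1$ be continuous, compactly supported in $(0,1)$, and equal to one on $[\gamma^2,1-\gamma^2]$. Define
\[
Z_b(\rho;t,\eta)=\kappa(\rho)\,\chi(\rho)^{-1/2}\,Y(\rho)_b^\rho(t,\eta).
\]
These functions are bounded and equicontinuous in $\rho\in[0,1]$. Let $\bar\eta_b$ be the average of $\eta$ over $B_k(x(b))\setminus b$, and put $Z_b^*=Z_b(\bar\eta_b;t,\eta)$. By the law of large numbers, the $L^2(\nu_\rho)$ norm of $Z_b^*-Z_b(\rho)$ tends to zero as $k\to\infty$, uniformly in $L,b,t,\rho$. We fix $k$ so that it is at most $\gamma$.

Let $\tilde P$ be the law of the process with exchange rates $L^2r_b\exp(\eps_bZ_b^*/L)$, and with the original baths and initial configuration. Let $Q_L$ be obtained from $\tilde P$ by refinement, so that $H(Q_L|\tilde P)=o(L^d)$.

{\bf Step 2: the tilted limit.} Let $Z$ be a field. Apply \eqref{eq:mart} for the tilted process with $f=\pm s\eps_bZ_b/L$. Let $L\to\infty$ and then $s\to0$. This gives
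\begin{equation}\label{eq:tilt}
\bW(Z)+\bV(rZ)=(Z^*,Z)+o(1).
\end{equation}
By Girsanov's formula and \eqref{eq:tilt},
\[
L^{-d}H(Q_L)=\bW(Z^*)+\bV(rZ^*)-\tfrac12(Z^*,Z^*)+o(1)=\tfrac12(Z^*,Z^*)+o(1).
\]
In particular $(Q_L)$ is sharp. Let $(u',J')$ be its limit, so that $u'(0)=u_0$.

We use the notation of Section \ref{sec:ident} for this sequence, with $\delta$ small. By \eqref{eq:LE}, the field $Z^*$ is asymptotically within $C\gamma$ of $(\kappa(u')\chi(u')^{-1/2}Y(u'))^\sharp$ in the norm defined by $(\cdot,\cdot)$. So \eqref{eq:iso} and \eqref{eq:Yu} give
\begin{equation}\label{eq:cost}
\lim L^{-d}H(Q_L)\le\iint a\cdot D(x,u')a+C\gamma .
\end{equation}
Similarly, \eqref{eq:tilt} gives, for $Y\in1_{\mathcal U}\cH_T$,
\[
\Big|\langle W,Y\rangle+\langle V,R[u']Y\rangle-2\big\langle\sqrt{\chi(u')}\,S_{u'}a,R[u']Y\big\rangle\Big|\le C\gamma\|Y\| .
\]
Here we also used $(1-\kappa)\sqrt\chi\le\gamma$. Take $Y=S_{u'}p$, use \eqref{eq:ident} and \eqref{eq:S}, and let $\delta\to0$. We find
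\[
\big\|J'+D(x,u')\nabla u'-2\sqrt{\chi(u')}\,D(x,u')a\big\|_{L^2}\le C\gamma .
\]
The set $\{\chi(u')=0\}$ causes no difficulty, because all three terms vanish there.

{\bf Step 3: conclusion.} By Lemma \ref{lem:pde}(b), as $\gamma\to0$ we have $\Phi(u',J')\to\Phi(u,J)$, and the right side of \eqref{eq:cost} tends to $I(u,J)$. For small $\gamma$, refinement ensures that $Q_L(\Phi_L\in O)=1$ eventually. Jensen's inequality then gives $P(\Phi_L\in O)\ge e^{-H(Q_L)}$. This proves the lower bound.

It remains to show that the rate function is good. Let $y_n$ be points of rate at most $h$. By the lower bound, if $n=n(L)\to\infty$ slowly enough, then
\[
P(|\Phi_L-y_n|<1/n)\ge e^{-(h+o(1))L^d}.
\]
Condition on this event, refine, and use \eqref{eq:main}. This produces a finite cluster point of $(y_n)$ with rate at most $h$. So the level sets are compact. \qed

\subsection{Proof of Theorem \ref{thm3}}

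Start the process from $\mu^{(L)}$, and fix $\psi$ and $\delta$. By Lemma \ref{lem:pde}(c), there is $T$ such that $|\int c(u(T)-\bar u)\psi|<\delta$ for every solution $u$ of the heat equation.

Suppose that (a) fails. Then along some ultrafilter the event $\{|\pi_T(\psi)-\int c\bar u\psi|>\delta\}$ has probability $e^{-o(L^d)}$. Condition on it and refine. By \eqref{eq:main}, the limit is a solution of the heat equation, and it satisfies $|\int c(u(T)-\bar u)\psi|\ge\delta$. This contradiction proves (a).

By (a), the stationary process is sharp, with profile $\bar u$ and zero cost. So \eqref{eq:main} gives $J=-D(x,\bar u)\nabla\bar u$. Since $\E\,N_b(t)=L^2t\,\mu^{(L)}(r_b\eps_b)$, this is (b). Part (c) is \eqref{eq:LE}.

For the last statement, pass to a convergent subsequence of any given subsequence. Along it, (c) shows that the mean energy converges to $\bar u$ in $L^1$, and the claim follows. \qed

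\section*{Appendix}

We prove Lemma \ref{lem:pde}. We use the standard chain rule and the Aubin--Lions lemma for the triple $H^1_0\subset L^2(c\,dx)\subset H^{-1}$.

\medskip
{\bf Proof of (a).} Let $(u,J)$ and $(u',J')$ be two solutions, and put $w=u-u'$. Let $\beta_\delta(0)=0$ and $\beta_\delta'(s)=\min(1,s_+/\delta)$. Both $D$ and $\sqrt\chi\,D$ are H\"older continuous in $\rho$ with exponent $1/2$. Hence
\begin{align*}
\frac d{dt}\int c\,\beta_\delta(w)&=\frac1\delta\int_{\{0<w<\delta\}}\nabla w\cdot(J-J')\\
&\le\frac1\delta\int_{\{0<w<\delta\}}\Big(-\frac{|\nabla w|^2}K+C\sqrt w\,(|\nabla u'|+|a|)|\nabla w|\Big)\\
&\le C\int_{\{0<w<\delta\}}(|\nabla u'|+|a|)^2 .
\end{align*}
The time integral of the last expression tends to zero with $\delta$. So $\int c\,w_+$ is nonincreasing.

\medskip
{\bf Proof of (b).} Testing the equation with $u_n-g$ bounds $u_n$ in $L^2(0,T;H^1)$ and $J_n$ in $L^2$. Along a subsequence, $u_n$ converges strongly in $L^2$, while $\nabla u_n$ and $J_n$ converge weakly. Equicontinuity in $H^{-1}$ gives weak convergence at each time. The coefficients converge boundedly in measure. So the limit solves \eqref{eq:control} with the same initial value, and it equals $(u,J)$ by (a).

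\medskip
{\bf Proof of (c).} Testing with $(\bar u-\sup g)_+$ and $(\inf g-\bar u)_+$ shows that a stationary solution takes values in $[\inf g,\sup g]$. On this interval $D$ is Lipschitz in $\rho$.

Let $w=\bar u-\bar u'$ be the difference of two stationary solutions. Test with the function equal to $1/\delta-1/w$ on $\{w>\delta\}$ and to zero elsewhere. This gives
\[
\int_{\{w>\delta\}}\frac{|\nabla w|^2}{w^2}\le C\int|\nabla\bar u'|^2 .
\]
By the Poincar\'e inequality, $\int_{\{w>\delta\}}\log^2(w/\delta)$ is bounded uniformly in $\delta$. Hence $w\le0$, and uniqueness follows by symmetry.

The solutions with $a=0$ and initial values $0$ and $1$ exist for all times by Theorem \ref{thm1}, whose proof used only part (a). By (a) they are monotone in time, and every other solution lies between them. Their energies on the intervals $[t,t+1]$ are uniformly bounded. As in (b), their limits are therefore stationary solutions. This proves that $\bar u$ exists and that both limits equal $\bar u$, which gives the uniform convergence. \qed

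\end{document}
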